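\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Sone}{\mathcal{S}_1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Two weight testing without ellipticity]{A two weight testing theorem for real analytic Calder\'on--Zygmund kernels, with arbitrary measures and no ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

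\begin{abstract}
Let $K$ be any homogeneous kernel on $\R^n$ that is real analytic away from the origin, and let $\sigma,\omega$ be any locally finite positive Borel measures. We show that the singular integral with kernel $K$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ \emph{if and only if} it is bounded on the functions
\[
\mathbf 1_Q(y)\sum_{i=1}^N c_i\,\overline{K(x_i-y)},\qquad Q\text{ a cube},\quad x_i\notin 3Q,
\]
and the dual condition holds. Here $N$ depends only on $K$. No ellipticity, doubling or Muckenhoupt condition is assumed. In dimensions one and two the translates of the kernel can be replaced by polynomials. In general they cannot, and the theorem is false for $C^\infty$ kernels.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The $T1$ theorem of David and Journ\'e \cite{DaJo} decides whether a Calder\'on--Zygmund operator is bounded on $L^2(\R^n)$ by testing it, and its adjoint, on indicators of cubes. The two weight problem asks for a criterion of the same kind for the inequality
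\[
\|T(f\sigma)\|_{L^2(\omega)}\le \fN\,\|f\|_{L^2(\sigma)},
\]
where $\sigma$ and $\omega$ are arbitrary measures. For the Hilbert transform such a criterion was conjectured by Nazarov, Treil and Volberg, see \cite{NTV2}. It was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LaSaShUr} and Lacey \cite{Lac}, and extended to common point masses by Hyt\"onen \cite{Hyt2}. Those proofs use the monotonicity of the kernel.

Sawyer \cite{Saw} took up general smooth kernels for doubling measures, using polynomial testing and the weighted Alpert wavelets of \cite{RaSaWi}; see also \cite{AlSaUr}. He contrasted this with the harder problem of describing \emph{all} measure pairs for a fixed operator. That problem has recently been solved for the vector of Riesz transforms by Li, Shen, Volberg and Wick \cite{LSVW}. See \cite{LSSW} for the $L^p$ version and \cite{CaLiZh} for the Bergman projection.

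These characterizations all pass through Muckenhoupt conditions with tails, whose necessity comes from a lower bound for the kernel. Such \emph{ellipticity} is a severe restriction. When $n\ge2$, every real continuous kernel with mean zero on the sphere vanishes on a cone, and the Muckenhoupt conditions need not hold. For instance, the Riesz transform $R_1$ is zero for any two measures on the hyperplane $x_1=0$.

Without ellipticity, indicators are also the wrong test functions. Take $K(z)=z_1z_2/|z|^5$ in $\R^3$, and
\[
\omega=\sum_{a=1}^m4^a\delta_{(2^{-a},0,1)},\qquad \sigma=\sum_{b=1}^m4^b\delta_{(0,-2^{-b},0)}.
\]
In the natural orthonormal bases all entries of the operator are comparable to $1$, so its norm is about $m$. On indicators of arbitrary sets, it and its adjoint have norm $O(\sqrt m)$.

In this paper we allow arbitrary measures and arbitrary real analytic homogeneous kernels, and we:
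\begin{enumerate}
\item characterize the two weight inequality by a dual pair of testing conditions, with no side condition (Theorem \ref{main});
\item show that polynomial testing suffices for all such kernels on the line and in the plane (Corollary \ref{poly});
\item show that polynomials do not suffice in general, and that analyticity cannot be weakened to smoothness (Theorem \ref{sharp}).
\end{enumerate}

\subsection{Discussion of methodology}
The closest earlier argument is the first half of \cite{LSVW}. It derives the norm inequality from polynomial testing and the one-tailed Muckenhoupt conditions, using higher order cancellation and the matrix Carleson Embedding Theorem of Culiuc and Treil \cite{CuTr}; see also \cite{BCTW}. We keep both of these ideas. We also use the random grids of \cite{NTV1}, averaged as in \cite{Hyt1}, and the absorption of a small multiple of the norm as in \cite{Saw}.

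The new difficulty is that the measures may sit extremely close to the zero set of $K(x-y)$, so that Calder\'on--Zygmund size and smoothness estimates give no information. Three tools replace them.

\begin{enumerate}
\item Far translates of $K$ lie close to a space of bounded dimension, in a \emph{relative} sense that is uniform over all measures (Proposition \ref{cone}). This rests on a quantitative Noetherian property of analytic families. Related uniform versions of Weierstrass division and of coefficient bounds appear in \cite{DeDr,BiNo,CPW}.
\item These spaces are not nested, so there are no wavelets. We use instead an increasing sequence of positive contractions built from the operator itself.
\item The Muckenhoupt information that remains differs from one direction to another. We order the dyadic cubes along each orthant, and move the tail of the operator onto boundedly many ancestors. A Carleson Embedding Theorem with bounded memory then handles all the orthants together.
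\end{enumerate}

\section{The norm inequality and the testing conditions}

An \emph{analytic kernel} is a real analytic function $K:\R^n\setminus\{0\}\to\C$ with $K(tz)=t^{-d}K(z)$ for $t>0$, where $d\in\C$. This includes the $\alpha$-fractional case $d=n-\alpha$. Examples are the kernels of polynomials in the Riesz transforms, the homogeneous derivatives of fundamental solutions of elliptic systems, and the one-sided kernels $z_+^{-1+i\gamma}$ on the line. Vector kernels can be treated one component at a time.

Let $\sigma,\omega$ be locally finite positive Borel measures, possibly with common point masses. For compactly supported $f\in L^2(\sigma)$ put
\[
T_\delta f(x)=\int_{|x-y|>\delta}K(x-y)f(y)\,d\sigma(y),\qquad
\fN=\sup_{\delta>0}\|T_\delta\|_{L^2(\sigma)\to L^2(\omega)}.
\]
Cubes are half open with sides parallel to the axes. The cube $Q$ has center $c_Q$ and side length $\ell(Q)$.

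We call $e_x(y)=\overline{K(x-y)}$ the \emph{section} with pole $x$. The \emph{kernel testing constant} $\fT_N$ is the best constant in
\begin{equation}\label{test}
\|T_\delta v\|_{L^2(\omega)}\le\fT_N\|v\|_{L^2(\sigma)},\qquad v=\mathbf 1_Q\sum_{i=1}^Nc_ie_{x_i},
\end{equation}
taken over all $\delta>0$, cubes $Q$, poles $x_i\notin3Q$ and scalars $c_i$. The constant $\fT_N^{\rm loc}$ is defined in the same way, with the norm on the left taken over $3Q$ only. The constant $\fT_N^{\rm poly}$ is defined by \eqref{test} with $v=\mathbf 1_Qp$, where $p$ is a polynomial of degree at most $N$. The \emph{Hilbert--Schmidt constant} $\cA$ is given by
\[
\cA^2=\sup_Q\int_{\R^n\setminus3Q}\int_Q|K(x-y)|^2\,d\sigma(y)\,d\omega(x).
\]
If $K$ has no zeros, this is a one-tailed Muckenhoupt constant with a hole. A star denotes the dual constant, in which $K(z)$ is replaced by $\overline{K(-z)}$ and the measures are interchanged.

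\section{The main theorems}

\begin{theorem}\label{main}
For every analytic kernel $K$ there is an integer $N$ such that, for all locally finite positive Borel measures $\sigma$ and $\omega$,
\[
\fN\approx\fT_N+\fT_N^*\approx\fT_N^{\rm loc}+\fT_N^{{\rm loc},*}+\cA+\cA^*.
\]
The implied constants depend only on $K$.
\end{theorem}

\begin{corollary}\label{poly}
Let $K$ be an analytic kernel. If $n\le2$, or if $K$ is a polynomial times a power of $|z|$, then $\fN\approx\fT_N^{\rm poly}+\fT_N^{{\rm poly},*}$ for some $N=N(K)$.
\end{corollary}

\begin{theorem}\label{sharp}
Fix $d$. The suprema below are over pairs of finitely supported measures.
\begin{enumerate}
\item There is an analytic kernel on $\R^6$ with $\sup\fN/(\fT_N^{\rm poly}+\fT_N^{{\rm poly},*})=\infty$ for every $N$.
\item There is a homogeneous $K\in C^\infty(\R^2\setminus\{0\})$ with $\sup\fN/(\fT_N+\fT_N^*)=\infty$ for every $N$.
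\end{enumerate}
\end{theorem}

\section{Preliminaries on analytic families}

\subsection{Definable families}
\emph{Definable} means globally subanalytic, that is, definable in the o-minimal structure generated by the real field and the restrictions of analytic functions to compact boxes \cite{DeDr}. First order formulas in definable data give definable sets. We use the following facts. The first two are in \cite{Dri}, and the third is the preparation theorem of Parusi\'nski and Lion--Rolin \cite{Par,LiRo}.

\begin{description}
\item[Uniform finiteness] The sets in a definable family have boundedly many connected components.
\item[Choice] A point can be chosen definably from each set in a definable family of nonempty sets.
\item[Preparation] Let finitely many definable real functions $\varphi(a,t)$, $t>1$, be given. For each $a$, the ray $(1,\infty)$ is a union of boundedly many points and intervals $(t_1,t_2)$. On each interval either $t_2\lesssim t_1$, or each of the functions has the form
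\begin{equation}\label{prep}
\varphi(a,t)=\beta_0\,t^{e/p}\,u(b,\beta_1t^{1/p},\beta_2t^{-1/p}).
\end{equation}
Here the reals $\beta_i$ and the vector $b$ do not depend on $t$. The argument of $u$ stays in a compact set near which $u$ is analytic and nonzero. The integers $e$ and $p>0$, the function $u$ and the compact set come from a finite list.
\end{description}
The alternative $t_2\lesssim t_1$ covers the cells on which the center of preparation is not zero.

Let $U$ be the unit polydisc in $\C^m$. A \emph{family} is a set of holomorphic maps $f_a:U\to\C^\nu$ such that $(a,z)\mapsto f_a(z)$ is definable. A subset of a family is \emph{bounded} if it is uniformly bounded on compact sets. Subsets need not be definable. Constants in this section depend on the family, but never on the subset.

\begin{lemma}\label{normal}
In a scalar family, the functions $f_a/\sup_{U/2}|f_a|$, $f_a\ne0$, are relatively compact for locally uniform convergence, and $0$ is not a limit point. Hence $\sup_{E'}|f_a|\lesssim\sup_E|f_a|$ whenever $E,E'\subset U$ are fixed compact sets and no nonzero holomorphic function vanishes on $E$.
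\end{lemma}

\begin{proof}
By uniform finiteness, the restriction of $f_a$ to a complex line through $0$ is constant or $p$-valent, with $p$ fixed. A $p$-valent function $\sum c_k\zeta^k$ on the disc is bounded by $C_p\max_{k\le p}|c_k|(1-|\zeta|)^{-2p}$ \cite[Theorem 2.3]{Hay}. Now apply Montel's theorem.
\end{proof}

\subsection{A quantitative Noetherian property}

\begin{lemma}\label{noether}
Given a family, there are $N,C$ and $\rho>0$ with the following property. Every nonempty bounded subset $\cF$ contains $g_1,\dots,g_N$ such that each $f\in\cF$ equals $\sum c_ig_i$ on $\rho U$, with $c_i$ holomorphic and $|c_i|\le C$.
\end{lemma}

\begin{proof}
We use induction on $m$. Let $s$ be the rank of $\cF$ over the meromorphic functions; we may assume $s\ge1$. Fix $s$ coordinates in which some $s$ members of $\cF$ have a nonzero minor. Choose $g_1,\dots,g_s\in\cF$ whose minor $\Theta$ maximizes $\sup_{U/2}|\Theta|$ up to a factor $2$. By Cramer's rule,
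\begin{equation}\label{cramer}
\Theta f=\sum_{i=1}^s\Theta_i(f)g_i,\qquad f\in\cF,
\end{equation}
where the $\Theta_i(f)$ are minors too. If $m=0$ we are done. Otherwise divide all the minors by $\sup_{U/2}|\Theta|$, so that $|\Theta_i(f)|\le2$ on $U/2$.

By Lemma \ref{normal}, $\Theta$ now lies in a fixed compact set of nonzero functions. So for one of finitely many choices of linear coordinates $(z',z_m)$, and of a polydisc $U'\times\{|z_m|\le r\}\subset U/2$ centered at $0$, we have
\begin{equation}\label{regular}
|\Theta|\gtrsim1\quad\text{on }U'\times\{r/2\le|z_m|\le r\}.
\end{equation}
The number $k$ of zeros of $\Theta(z',\cdot)$ in the disc is bounded. Weierstrass division gives
\[
\Theta_i(f)=q_i(f)\Theta+R_i(f),
\]
where $R_i(f)$ is a polynomial in $z_m$ of degree less than $k$. By \eqref{regular} and the Cauchy integral formulas for the division, $q_i(f)$ and the coefficients of $R_i(f)$ are holomorphic and $O(1)$ for $z'\in U'$, $|z_m|<3r/4$.

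The polynomial $R_i(f)(z',\cdot)$ is the only one of degree less than $k$ for which $(\Theta_i(f)-R_i(f))/\Theta$ is bounded on the disc. It is therefore definable in the parameters of $f,g_1,\dots,g_s$. So the vectors $R(f)$, consisting of all coefficients of all the $R_i(f)$, form a bounded subset of one of finitely many families in $m-1$ variables. By induction there are boundedly many $f_l\in\cF$ with $R(f)=\sum c_l(z')R(f_l)$ and $|c_l|\lesssim1$ on a smaller polydisc. Then \eqref{cramer} gives
\begin{equation}\label{combine}
f=\sum_lc_lf_l+\sum_i\Big(q_i(f)-\sum_lc_lq_i(f_l)\Big)g_i,
\end{equation}
which is the required representation.
\end{proof}

We also need a version that holds across arbitrarily many scales, with a polynomial loss. Fix $c>0$, and consider a definable family of holomorphic maps $f_a:\Sigma\times U\to\C^\nu$, where
\[
\Sigma=\{w\in\C:t_1<|w|<t_2,\ |\arg w|<c\}
\]
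and $1\le t_1<t_2\le\infty$ are among the parameters.

\begin{lemma}\label{sector}
There are $N,C,q$ and $\rho>0$ with the following property. Every nonempty bounded subset $\cF$ with a common $\Sigma$ contains $g_1,\dots,g_N$ such that, for $f\in\cF$, real $w\in[2t_1,t_2/2]$ and $\xi\in\rho U$,
\[
f(w,\xi)=\sum c_ig_i(w,\xi)\quad\text{with numbers }|c_i|\le Cw^q.
\]
\end{lemma}

\begin{proof}
Call an interval \emph{short} if the ratio of its endpoints is bounded. For a small fixed $c'$ write $h^w(\zeta,\xi)=h(w(1+c'\zeta),\xi)$. Lemma \ref{noether}, applied to the maps $f^w$, takes care of any bounded number of short subintervals of $[2t_1,t_2/2]$.

We repeat the preceding induction on $m$. Let $\|h\|_w$ be the supremum of $|h^w|$ on half the unit polydisc. For minors $h$, Lemma \ref{normal} gives $\|h\|_{w'}\approx\|h\|_w$ when $w\le w'\le(1+c'/8)w$. Iterating, $w^{-q}\lesssim\|h\|_w/\|h\|_{2t_1}\lesssim w^q$ for some $q$. Choose $\Theta$ to be maximal for $\|\cdot\|_{2t_1}$ up to a factor $2$. Then \eqref{cramer} holds with
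\[
\|\Theta_i(f)\|_w\lesssim w^{2q}\|\Theta\|_w .
\]

For small fixed $\eta$, the set of $w$ with $\sup_{\xi\in U/2}|\Theta(w,\xi)|<\eta\|\Theta\|_w$ contains no interval $[w,(1+c'/8)w]$, again by Lemma \ref{normal}. By uniform finiteness it is a union of boundedly many short intervals, which we discard. If $m=0$, \eqref{cramer} finishes the proof.

For the remaining $w$, the functions $\Theta^w/\|\Theta\|_w$ lie in a compact set of functions that do not vanish identically on $\zeta=0$. So one of finitely many choices of coordinates and polydisc in $\xi$ gives \eqref{regular} for this function, uniformly for $\zeta$ in a fixed small disc. The set of $w$ for which a given choice works is definable. This leaves boundedly many intervals $(t_1',t_2')$, on each of which a single choice works.

Over a narrower sector based on such an interval, divide as before, with $w$ as a holomorphic parameter. The quotients are $O(|w|^{2q})$. The induction hypothesis applies to $R(f)$, and \eqref{combine} gives the result on $[2t_1',t_2'/2]$. The two remaining pieces are short.
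\end{proof}

\section{Finite rank approximation of kernel sections}

Let $\Gamma=\{x:\sum_ix_i\ge\frac12\max_i|x_i|\}$. Note that $|x-y|\approx|x|+|y|$ for $x\in\Gamma$ and $y\in-\Gamma$. Write $K(z)=F(z)|z|^{-d}$. The function $F$ is homogeneous of degree zero. For small $c$ it extends to a bounded definable holomorphic function on $\{|\operatorname{Im}z|<c|\operatorname{Re}z|\}$.

\begin{proposition}\label{cone}
For each integer $D\ge1$ there are $M,r,C$ such that, for every finite measure $\mu$ of bounded support in $-\Gamma$, there is a space $V$ of dimension at most $r$ with
\[
\dist_{L^2((1+|y|)^{-M}\mu)}(e_x,V)\le C|x|^{-D}\|e_x\|_{L^2(\mu)},\qquad x\in\Gamma,\ |x|\ge1.
\]
\end{proposition}

\begin{proof}
We ignore the complex conjugation, and begin with $F$ in place of $K$. For $\varepsilon>0$ put
\[
f_x=\frac{F(x-\cdot)}{\|F(x-\cdot)\|_{L^2(\mu)}+\varepsilon}.
\]
No constant below depends on $\varepsilon$ or $\mu$.

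\textbf{Step 1: a definable majorant.} Apply Lemma \ref{sector} to $f_x(w(\theta+c'\xi))$ for finitely many unit vectors $\theta\in-\Gamma$, with $t_1=1$ and $t_2=\infty$. Apply Lemma \ref{noether} on finitely many small balls covering $-\Gamma\cap\{|y|\le3\}$. We obtain an integer $q$ and boundedly many $x_i$ such that
\[
|f_x(y)|\le S(y):=C(1+|y|)^q\sum_i|f_{x_i}(y)|,\qquad y\in-\Gamma,\ x\in\Gamma,\ |x|\ge1.
\]
Moreover $\|(1+|y|)^{-q}S\|_{L^2(\mu)}\lesssim1$. Let
\[
\cE=\{(x,\lambda):x\in\Gamma,\ |x|\ge1,\ 0<\lambda\le1/\varepsilon,\ \lambda|F(x-\cdot)|\le S\text{ on }-\Gamma\},
\]
and identify $(x,\lambda)$ with $\lambda F(x-\cdot)$. The set $\cE$ contains every $f_x$. It belongs to a fixed definable family, since $\mu$ enters only through boundedly many real parameters.

We claim that there is a space $V$ of Borel functions, of bounded dimension, such that for each $f=(x,\lambda)\in\cE$ some $v\in V$ satisfies
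\begin{equation}\label{claim}
|f(y)-v(y)|\lesssim|x|^{-D}(1+|y|)^{4D}S(y),\qquad y\in-\Gamma.
\end{equation}

\textbf{Step 2: one range of scales.} Let $t\ge1$ and $\cE'\subset\cE\cap\{|x|\ge t\}$. Apply Lemma \ref{noether} to $\xi\mapsto\lambda F(x-c't\xi)$, and expand the coefficients by Taylor's formula. We get boundedly many $g_i\in\cE'$ such that each $f\in\cE'$ satisfies
\begin{equation}\label{weak}
\Big|f(y)-\sum_ip_i(y/t)g_i(y)\Big|\le C(|y|/t)^{2D}S(y),\qquad y\in-\Gamma,
\end{equation}
for some polynomials $p_i$ of degree less than $2D$ with coefficients at most $C$. For $|y|\gtrsim t$ this holds term by term. This proves \eqref{claim} in any range $t\le|x|\lesssim t^2$.

\textbf{Step 3: all scales.} Now take $\cE'=\cE\cap\{|x|=t\}$. The property \eqref{weak} is first order, so we can choose $g_i=(x_i(t),\lambda_i(t))$ definably in $t$ and the parameters. Apply preparation to the $\lambda_i(t)$ and to the coordinates of the $x_i(t)/t$. By Step 2, it suffices to treat one interval $(t_1,t_2)$ on which \eqref{prep} holds, and only
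\begin{equation}\label{range}
C_1t_1^2\le t\le t_2^{1/2}/C_1,
\end{equation}
where $C_1$ is large.

Fix $i$, drop it from the notation, and put $w=t^{1/p}$ with a common $p$. Then $\lambda(t)\approx\beta w^e$ for some $\beta>0$ and integer $e$. On the complex annulus $Ct_1\le|w|^p\le t_2/C$, the last two arguments of $u$ in \eqref{prep} are small if $C$ is large. A term $\beta_0w^{e'}$ with $e'\ne0$ that is $O(1)$ on $(t_1,t_2)$ is small there too. Hence $\xi(w)=x(t)/t$ extends holomorphically and definably to the annulus, and stays as close as we wish to a real unit vector. So
\[
h_y(w)=\beta w^eF\big(\xi(w)-y/w^p\big)
\]
is holomorphic for $C(t_1+|y|)\le|w|^p\le t_2/C$.

For positive $w$ and all $y\in-\Gamma$, $h_y(w)$ equals $g(y)$ times a factor that is comparable to $1$ and independent of $y$. Thus $|h_y(w)|\lesssim S(y)$ for positive $w$. Apply Lemma \ref{normal} on a disc centered on the positive axis, and then along a chain of boundedly many discs around each circle. After increasing $C$, we find $|h_y|\lesssim S(y)$ on the whole annulus.

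Let $\gamma_j(y)$ be the Laurent coefficients of $h_y$, with $\gamma_j(y)=0$ if the annulus is empty. Cauchy's estimates give
\[
|\gamma_j(y)|w^j\lesssim S(y)\Big(\frac{Ct}{t_2}\Big)^{j/p},\qquad
|\gamma_{-j}(y)|w^{-j}\lesssim S(y)\Big(\frac{C(t_1+|y|)}t\Big)^{j/p},\qquad j\ge0 .
\]
In the range \eqref{range} it follows that
\[
\Big|h_y(w)-\sum_{|j|\le2Dp}\gamma_j(y)w^j\Big|\lesssim t^{-D}(1+|y|)^{2D}S(y).
\]
Indeed, if $C(t_1+|y|)\le t/2$ we sum the two tails, and otherwise we estimate each term on the left. The functions $\gamma_j$ do not depend on $t$. With \eqref{weak}, this proves \eqref{claim} once $V$ contains their products with polynomials of degree less than $2D$.

\textbf{Step 4: conclusion.} Integrating \eqref{claim} gives the estimate for $F$, with $M=2q+8D$ and with $\|F(x-\cdot)\|+\varepsilon$ on the right. Let $\Pi$ be a weak limit point, as $\varepsilon\to0$, of the orthogonal projections onto the resulting spaces. Then $0\le\Pi\le1$, the rank of $\Pi$ is bounded, and $\dist(e,\operatorname{ran}\Pi)^2\le\langle(1-\Pi)e,e\rangle$ for all $e$. This removes $\varepsilon$.

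Finally let $k_x(y)=|x|^d|x-y|^{-d}$, and let $p_x$ be its Taylor polynomial of degree $D-1$ at $0$. On $-\Gamma$,
\[
|k_x|\gtrsim(1+|y|)^{-|d|},\qquad |p_x|\lesssim(1+|y|)^D,\qquad|k_x-p_x|\lesssim|x|^{-D}(1+|y|)^{D+|d|}.
\]
Apply the result for $F$ to the measure $(1+|y|)^{-2|d|}\mu$, multiply $V$ by the polynomials of degree less than $D$, and increase $M$.
\end{proof}

The proposition persists under translations, dilations and coordinate reflections, and when $M$ is increased.

\begin{proposition}\label{cube}
Fix an integer $D\ge0$. Let $\mu$ be a finite measure on a cube $Q$, let $X\subset\R^n\setminus3Q$ be bounded, and let $0<\varepsilon\le\frac12$. There is $V\subset L^2(\mu)$, spanned by at most $C_D\log^n(1/\varepsilon)$ sections with poles in $X$, such that
\[
\dist(e_x,V)\le\varepsilon\Big(\frac{\ell(Q)}{\dist(x,Q)}\Big)^D\|e_x\|_{L^2(\mu)},\qquad x\in X.
\]
\end{proposition}

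\begin{proof}
Let $Q$ be the unit cube centered at $0$, and let $\eta$ be small. Put $e_x'=\dist(x,Q)^De_x/\|e_x\|$, omitting sections of norm zero. We first find a space $V_0$ of dimension $m\lesssim\log^n(1/\eta)$ with $\dist(e'_x,V_0)\lesssim\eta$.

For $\dist(x,Q)\ge1/\eta$, use Proposition \ref{cone} with exponent $D+1$ at each corner of $Q$. For the other $x$, split $Q$ into boundedly many small cubes, and apply Lemma \ref{noether} to the functions $f_x$ on a fixed dilate of each. This gives $f_xk_x=\sum(c_ik_x)f_{x_i}$, where $|k_x|\approx1$ and $\|f_{x_i}\|_{L^2(\mu)}\le1$. Taylor polynomials of degree $O(\log1/\eta)$ approximate $c_ik_x$ to within $\eta^{D+1}$ on the small cube. The regularization in $f_x$ is removed as in Step 4.

Let $\Pi_0$ be the projection onto $V_0$. Among the vectors $\Pi_0e'_x$, $x\in X$, choose a basis of their span whose volume is maximal up to a factor $2$. Every $\Pi_0e'_x$ has coefficients at most $2$ in this basis. So every $e_x'$ is within $C(2m+1)\eta$ of the span of the chosen sections. Take $\eta=c\varepsilon^2$.
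\end{proof}

\section{Two Carleson Embedding Theorems}

Let $\mathcal D=\bigcup_j\mathcal D_j$ be a dyadic grid, with $\mathcal D_{j+1}$ finer than $\mathcal D_j$. Write $J^{(k)}$ for the $k$th ancestor of $J$, and $\widehat J=J^{(1)}$. Suppose that $P_Q$ is a positive contraction on $L^2(\mathbf 1_Q\sigma)$ for each $Q\in\mathcal D$, and that
\begin{equation}\label{Pj}
P_j:=\bigoplus_{Q\in\mathcal D_j}P_Q\le P_{j+1},\qquad\|P_Q^{1/2}\|_{\Sone}\lesssim1,
\end{equation}
where $\Sone$ is the trace class. Put $\triangle_j=P_{j+1}-P_j=\bigoplus_{Q\in\mathcal D_j}\triangle_Q$. Thus $\triangle_Q\ge0$ and $\sum_Q\triangle_Q\le1$.

Let $(a_J)_{J\in\cJ}$ be a finite family of bounded operators from $L^2(\sigma)$ to Hilbert spaces, where $\cJ\subset\mathcal D$. We call it \emph{Bessel} with constant $B$ if $\sum\|a_Jf\|^2\le B^2\|f\|^2$. We call it \emph{tested} with constant $B$ if the column operators satisfy
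\[
\big\|(a_JP_Q^{1/2})_{J\subset Q}\big\|_{\Sone}\le B,\qquad Q\in\mathcal D .
\]
By \eqref{Pj}, Bessel families are tested.

\subsection{A trace class embedding}
The variational problem and the extrapolation in the next proof are adapted from \cite{CuTr}.

\begin{theorem}\label{CET}
If $(A_Q)$ is tested with constant $1$ and $A_Q=A_Q\mathbf 1_Q$, then $\sum\|A_QP_Qf\|^2\le8\|f\|^2$.
\end{theorem}

\begin{proof}
Composing on the left with projections, we may assume that each $A_Q$ has finite rank. Let $S_Q=(A_R)_{R\subset Q}$ and $H_Q=P_Q^{1/2}S_Q^*S_QP_Q^{1/2}$. For $u$ in the range of $P_Q^{1/2}$ let $|u|_Q=\min\{\|h\|:P_Q^{1/2}h=u\}$. For $s>0$ put
\[
B_Q=\max_u\big(2\operatorname{Re}\langle f,u\rangle-|u|_Q^2-s\|S_Qu\|^2\big)\in[0,\|\mathbf 1_Qf\|^2].
\]
The maximum is attained at $u_Q(s)=P_Q^{1/2}(1+sH_Q)^{-1}P_Q^{1/2}f$. Summing over the children $Q'$ of $Q$, \eqref{Pj} gives $\sum|\mathbf 1_{Q'}u|_{Q'}^2\le|u|_Q^2$. Hence $B_Q+s\|A_Qu_Q(s)\|^2\le\sum B_{Q'}$, and telescoping yields
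\begin{equation}\label{bell}
\sum_Q\|A_Qu_Q(s)\|^2\le\|f\|^2/s .
\end{equation}

Let $\lambda_l^2$ be the nonzero eigenvalues of $H_Q$, so that $\sum\lambda_l\le1$. Then
\[
\varphi(t):=A_Qu_Q(t^2)=\frac{p(t)}{\prod(1+\lambda_l^2t^2)}
\]
for a vector polynomial $p$, and $\varphi(\infty)=0$ by \eqref{bell}. On $\R$ this function has the same norm as $p(t)/\prod(1-i\lambda_lt)^2$. The proper rational functions with this last denominator have an orthonormal basis in $L^2(\R)$, the Takenaka--Malmquist basis, whose squared moduli are $\pi^{-1}\lambda_l/(1+\lambda_l^2t^2)$, each taken twice. Therefore $\sup\|\varphi\|^2\le\frac2\pi\int\|\varphi\|^2$. The interval $|t|\le\frac14$ thus carries at most $1/\pi$ of the integral, and so
\[
\|A_QP_Qf\|^2=\|\varphi(0)\|^2\le\int_{|t|>1/4}\|\varphi(t)\|^2\,dt .
\]
Sum over $Q$ and use \eqref{bell}.
\end{proof}

\subsection{Bounded memory}
A \emph{memory of size $r$} assigns to each cube $J$ that contains a member of $\cJ$ a set $\cM(J)$ of at most $r$ dyadic cubes containing $J$, in such a way that
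\begin{equation}\label{mono}
\cM(J)\subset\cM(\widehat J)\cup\{J\}.
\end{equation}

\begin{theorem}\label{memory}
Let $\cM$ be a memory of size $r$, and let $a_J=\sum_{R\in\cM(J)}a_{J,R}$ with $a_{J,R}=a_{J,R}\mathbf 1_R$. Suppose that, for $R=J^{(k)}\in\mathcal D_i$ and $m\ge0$,
\begin{equation}\label{smooth}
\|a_{J,R}\|\le2^{-nk},\qquad\|a_{J,R}(1-P_{i+m})^{1/2}\|\le2^{-nk-m/2}.
\end{equation}
If $(a_J)$ is tested with constant $1$, then it is Bessel with a constant depending only on $r$, $n$ and the constant in \eqref{Pj}.
\end{theorem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $\cJ_R$ consist of those $J\in\cJ$ for which $R$ is the largest cube in $\cM(J)$. Put
\[
\mathcal C(R)=\{I:J\subset I\subset R\text{ for some }J\in\cJ_R\},\qquad f_R=\sum_{I\in\mathcal C(R)}\triangle_If,
\]
and write $\mathbf 1_Rf=P_Rf+f_R+f_R'$. We apply $a_J$, $J\in\cJ_R$, to each of the three terms. The first is controlled by Theorem \ref{CET} with $A_R=(a_J)_{J\in\cJ_R}$.

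For the second, fix $R$. Since $\sum_J\|a_{J,R}\|^2\lesssim1$, the family $(a_J-a_{J,R})_{J\in\cJ_R}$ is tested. By \eqref{mono}, $R\in\cM(I)$ for all $I\in\mathcal C(R)$. So this family has the memory $\{R'\in\cM(I):R'\subsetneq R\}$, of size $r-1$. By induction $\sum_{J\in\cJ_R}\|a_Jf_R\|^2\lesssim\|f_R\|^2$. Each $I$ belongs to at most $r$ of the sets $\mathcal C(R)$, so
\[
\sum_R\|f_R\|^2\le\sum_R\sum_{I\in\mathcal C(R)}\langle\triangle_If,f\rangle\le r\|f\|^2 .
\]

For the third, put $\gamma_Q=\sum_{m\ge0}2^{-m/2}\|\triangle_{i+m}^{1/2}\mathbf 1_Qf\|$ for $Q\in\mathcal D_i$, so that $\sum\gamma_Q^2\lesssim\|f\|^2$. On a cube $R'\in\cM(J)$, the function $f_R'$ is the sum of $(1-\lim P_j)f$ and of some terms $\triangle_If$ with $I\subset R'$. Since $\triangle_j\le1-P_j$, \eqref{smooth} gives $\|a_Jf_R'\|\le\sum_k2^{-nk}\gamma_{J^{(k)}}$. By Minkowski's inequality, the $\ell^2$ norm of this over $J$ is $O(\sum_k2^{-nk/2}\|f\|)$.
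\end{proof}

\section{Proof of Theorem \ref{main} on kernel testing}

\subsection{Necessity of the Hilbert--Schmidt condition}
Apply Proposition \ref{cube} with $\mu=\mathbf 1_Q\sigma$, $D=0$ and $\varepsilon=\frac12$, and let $(v_i)$ be an orthonormal basis of $V$. For $x\in X$ and $\delta<\ell(Q)$,
\[
\|\mathbf 1_Qe_x\|_{L^2(\sigma)}^2\le\tfrac43\sum_i|T_\delta v_i(x)|^2 .
\]
Integrate over $X$, and let $X$ increase to $\R^n\setminus3Q$. We get $\cA\lesssim\fT_N$ once $N$ is large enough. Clearly $\fT_N^{\rm loc}\le\fT_N\le\fN$ and $\fT_N\le\fT_N^{\rm loc}+\cA$.

If $\cA+\cA^*=0$ the operator vanishes. So, after multiplying $\sigma$ by a constant, it remains to prove
\[
\fN\lesssim1+\fT_N+\fT_N^*\qquad\text{when }\cA+\cA^*=1.
\]

\subsection{Initial steps}
Put $L=4n$ and $M_0=64n$. Fix an integer $M\ge M_0$ for which Proposition \ref{cone} holds with $D=M_0$, for $K$, its dual, and their coordinate reflections.

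Fix $\delta$ and $\ell_0>\delta$. Let $\fN_0$ be the supremum of $\|T_\delta\mathbf 1_Q\|+\|\mathbf 1_QT_\delta\|$ over cubes of side $\ell_0$. It is finite, as we see by covering $Q$ with cubes of side $c\delta$ and using $\cA+\cA^*=1$. It suffices to bound $\fN_0$ independently of $\delta$ and $\ell_0$.

Cubes of $\mathcal D_j$ will have side $2^{-j}\ell_0$. Choose $j_1\ge0$ with $2^{-j_1}\ell_0\approx\delta$, and fix $\mathcal D_j$ for $j\ge j_1$. Choose the coarser generations at random, each independently and uniformly among the $2^n$ ways of grouping the previous one.

Two cubes $I,R$ of one generation are \emph{near} if $R\subset(2L+1)I$, and \emph{far} otherwise. Children of far cubes are far. Far cubes with near parents are \emph{partners}. The partners of $I$ lie in $(4L+3)I$, and the partners of the cubes $J^{(k)}$, $k\ge0$, partition the complement of $(2L+1)J$.

Let $T^j$ have kernel $K(x-y)$ when the cubes of $\mathcal D_j$ containing $x$ and $y$ are far, and kernel $0$ otherwise. Put $T=T^{j_1}$, which is not random. The kernel of $T-T_\delta$ is supported where $|x-y|\approx\delta$. Splitting it into Hilbert--Schmidt blocks of side $c\delta$ shows that $\|T-T_\delta\|\lesssim1$. Hence
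\begin{equation}\label{N0}
\fN_0\lesssim1+\sup_{\ell(Q_0)=3\ell_0}\|\mathbf 1_{Q_0}T\mathbf 1_{Q_0}\| .
\end{equation}
Fix such a cube $Q_0$, and \emph{restrict both measures to the concentric cube $Q^*$ of side $7\ell_0$}. The testing inequalities persist for cubes inside $Q^*$, and $\cA+\cA^*\le1$.

\subsection{The contractions}
For a cube $Q$ define $G_Q\ge0$ and $P_Q$ on $L^2(\mathbf 1_Q\sigma)$ by
\[
\langle G_Qv,v\rangle=\int_{\R^n\setminus(2L+1)Q}\Big(\frac{\dist(x,Q)}{\ell(Q)}\Big)^{2M}|\langle v,e_x\rangle_\sigma|^2\,d\omega(x),\qquad P_Q=\frac{G_Q}{1+G_Q}.
\]
They depend only on $Q$, and not on the grid. Put $G_j=\bigoplus_{Q\in\mathcal D_j}G_Q$. The dual objects on $L^2(\omega)$ carry a superscript $\omega$. Two far cubes of side at least $2\ell_0$ cannot both meet $Q^*$, so $G_j=P_j=0$ for $j<0$.

By Cauchy--Schwarz over the children, $G_{j+1}\ge2^{2M-n}G_j\ge2G_j$. Operator monotonicity of $t/(1+t)$ then gives
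\begin{equation}\label{rates}
\triangle_j\ge\tfrac12G_j(1+G_j)^{-2},\qquad\|(1-P_{j+m})^{1/2}G_j^{1/2}\|\le2^{-m/2}\quad(m\ge0).
\end{equation}
The second bound also holds with $P_j^{1/2}$ in place of $G_j^{1/2}$, because $P_j\le G_j$. By Cauchy--Schwarz over $\mathcal D_j$ we have $\|T^jv\|^2\lesssim\langle G_jv,v\rangle$. With \eqref{rates} and duality, this gives
\begin{equation}\label{square}
\sum_j\|T^j(1-P_j)f\|^2\lesssim\|f\|^2,\qquad\|(1-P_j^\omega)^{1/2}T^j\|\lesssim1 .
\end{equation}
The weight in $G_J^\omega$ likewise gives, for $J\in\mathcal D_j$,
\begin{equation}\label{decay}
\|(\triangle_J^\omega)^{1/2}T^j\mathbf 1_R\|\le2^{-kM}\quad\text{if $R$ is a partner of }J^{(k)} .
\end{equation}

Next take $V$ from Proposition \ref{cube}, with $D=M$ and $X=Q^*\setminus3Q$, and let $\Pi$ be the projection onto it. Then $\tr(1-\Pi)G_Q(1-\Pi)\le\varepsilon^2$, and so $\|(1-\Pi)P_Q^{1/2}\|\le\varepsilon$. As $\varepsilon$ is arbitrary, the $l$th singular value of $P_Q^{1/2}$ is $O(\exp(-cl^{1/n}))$. Thus \eqref{Pj} holds, and
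\begin{equation}\label{trace}
\|(1-\Pi)P_Q^{1/2}\|_{\Sone}\lesssim\varepsilon^{1/2},\qquad\|(1-P_{i+m})P_Q^{1/2}\|_{\Sone}\lesssim2^{-m/4}\quad(Q\in\mathcal D_i).
\end{equation}
Define
\[
\fS=1+\sup_{Q\subset Q^*,\ \ell(Q)\le\ell_0}\big(\|TP_Q^{1/2}\|_{\Sone}+\|T^*(P_Q^\omega)^{1/2}\|_{\Sone}\big).
\]
The range of $\Pi$ consists of test functions as in \eqref{test} if $N\ge N(\varepsilon)$. For such $N$,
\begin{equation}\label{S}
\fS\lesssim1+\fT_N+\fT_N^*+\varepsilon^{1/2}\fN_0,
\end{equation}
with a constant independent of $\varepsilon$. We will prove
\begin{equation}\label{goal}
\|\mathbf 1_{Q_0}T\mathbf 1_{Q_0}\|\lesssim\fS .
\end{equation}
The theorem follows from \eqref{N0}, \eqref{S} and \eqref{goal} on fixing a small $\varepsilon$ and absorbing $\fN_0$.

\subsection{Form splitting}
From now on $J$ denotes a cube that meets $Q_0$, and we write $\mathsf D_J=(\triangle_J^\omega)^{1/2}$. Since $\triangle_j^\omega\le P_{j+1}^\omega$, we have $\|\mathsf D_JT\|\lesssim\fS$. For $J\in\mathcal D_j$ and $j<j_1$ we also have $\mathbf 1_JT=\mathbf 1_JT\mathbf 1_{(2L+1)J}+\mathbf 1_JT^j$. So \eqref{square} gives
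\begin{equation}\label{onegen}
\sum_{J\in\mathcal D_j}\|\mathsf D_JTf\|^2\lesssim\fS^2\|f\|^2,\qquad-1\le j<j_1 .
\end{equation}

Let $f$ and $g$ be unit vectors supported in $Q_0$. By \eqref{square} and telescoping,
\[
\langle Tf,g\rangle=O(1)+\sum_{j=-1}^{j_1-1}\Big(\langle TP_jf,\triangle_j^\omega g\rangle+\langle T\triangle_jf,P_j^\omega g\rangle+\langle T\triangle_jf,\triangle_j^\omega g\rangle\Big).
\]
The third sum is $O(\fS)$ by \eqref{onegen}. The second is dual to the first.

Call $J$ \emph{good} if $(4L+3)J^{(k)}\subset J^{(2k+r_0)}$ for all $k\ge0$. The $k$th condition fails with probability $O(2^{-k-r_0})$. Fix $r_0=r_0(n)$ so that $J$ is good with probability $\pi_0\ge\frac12$. This probability is the same for all $J$. The goodness of $J\in\mathcal D_j$ depends only on the choices made at coarser generations, while $\langle TP_jf,\triangle_J^\omega g\rangle$ does not depend on them. So the expectation of the first sum is $\pi_0^{-1}$ times the expectation of the same sum over good $J$. By Cauchy--Schwarz, \eqref{goal} is reduced to the following statement.

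\begin{proposition}\label{bessel}
Fix a grid, and let $\cJ$ consist of the good cubes $J\in\mathcal D_j$, $-1\le j<j_1$, that meet $Q_0$. The family $a_J=\mathsf D_JTP_j$ is Bessel with constant $O(\fS)$.
\end{proposition}

This family is tested with constant $O(\fS)$. Indeed, for $J\subset Q$,
\[
a_JP_Q^{1/2}=\mathsf D_JTP_Q^{1/2}-\mathsf D_JT(1-P_j)P_Q^{1/2}.
\]
The first column has trace norm at most $\fS$. The second is summed over $j$ using \eqref{onegen} and \eqref{trace}.

Now write
\begin{equation}\label{split}
a_J=\sum_{R\text{ near }J}\mathsf D_JTP_R-\mathsf D_JT^j(1-P_j)+\mathsf D_JT^j .
\end{equation}
The middle family is Bessel by \eqref{square}. We will show that the last one has bounded memory, up to a Bessel error.

\subsection{The far form}
Assign to each ordered pair of partners $(I,R)$ one sign vector $\tau\in\{\pm1\}^n$ with $\tau_i(c_I-c_R)_i\ge0$ for all $i$. Then $\mathsf D_JT^j=\sum_\tau a_J^\tau$, where $a_J^\tau$ is the sum of $\mathsf D_JT^j\mathbf 1_R$ over the pairs $(J^{(k)},R)$ of type $\tau$. Fix $\tau$. After reflecting coordinates, we may assume that $\tau=(1,\dots,1)$.

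\subsubsection{Ordering the cubes}
For cubes of one generation write $R\le I$ if $c_R\le c_I$ in every coordinate. Let $W(I)$ be the union of all partners $R\le I$ of $I$, and let $Y(J)=\bigcup_{k\ge0}W(J^{(k)})$.

Given $J$, let $x^{(k)}$ be the cube containing $x$ in the generation of $J^{(k)}$. Let $k_J(x)$ be the largest $k\ge0$ for which $x^{(k)}$ is far from $J^{(k)}$, or $0$ if there is none. Put
\[
X(J)=\{x:x^{(k)}\ge J^{(k)}\text{ for }k=k_J(x)\}.
\]
The order passes to parents. Also, if $R\le I\le I'$ and one of the two steps is far, then $R$ and $I'$ are far. Using this in the coarser of the two generations involved, we obtain (G1)--(G3) below.
\begin{enumerate}
\item[(G1)] $X(J)\subset X(\widehat J)$ and $k_J\le k_{\widehat J}+1$.
\item[(G2)] If $x\in X(J)$, $y\in W(J^{(k)})$ and $l=\max(k,k_J(x))$, then $y^{(l)}\le x^{(l)}$ and these two cubes are far.
\item[(G3)] If $J'\subset Y(J)$ and $\ell(J')=2^{-m}\ell(J)$ with $m\ge0$, then $Y(J')\subset Y(J)$, $X(J)\subset X(J')$, and $k_{J'}\ge k_J+m$ on $X(J)$.
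\item[(G4)] Take the upper corner of $J$ as origin and $\ell(J)$ as unit. Then $W(J^{(k)})\subset-\Gamma\cap\{|y|\approx2^k\}$. If $x\in X(J)$ and $k_J(x)=k\ge1$, then $x\in\Gamma$ and $1\le|x|\approx2^k$.
\end{enumerate}
For (G4), note that every coordinate of $-y$, or of $x$, is at least $-2^k$, and that one of them is at least $L2^k$.

\subsubsection{Choosing the memory}
For $h\in L^2(\mathbf 1_{X(J)}\omega)$ define $u_h=\int h(x)e_x\,d\omega(x)$ on $Y(J)$. Consider the quadratic forms
\[
\Lambda_J(h)=\int|h|^22^{-M_0k_J}\,d\omega,\qquad\Phi_{J,I}(h)=\Big(\frac{\ell(J)}{\ell(I)}\Big)^M\|\mathbf 1_{W(I)}u_h\|_{L^2(\sigma)}^2\quad(I\supset J).
\]

\begin{lemma}\label{choose}
There is a memory $\cM=\cM^\tau$ of bounded size, with $J\in\cM(J)$, such that the forms $\sE_J=\Lambda_J+\sum_{I\in\cM(J)}\Phi_{J,I}$ satisfy
\begin{equation}\label{grow}
\|\mathbf 1_{W(J^{(k)})}u_h\|^2\le\sE_{J^{(k)}}(h)\le2^{k(M+1)}\sE_J(h),\qquad h\in L^2(\mathbf 1_{X(J)}\omega).
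\end{equation}
\end{lemma}

\begin{proof}
Regard $h\mapsto u_h$ as an operator from the norm $\Lambda_J^{1/2}$ into $L^2(\mathbf 1_{Y(J)}\sigma)$ with weight $2^{-kM}$ on $W(J^{(k)})$. By (G4), Proposition \ref{cone} applies to $\mu=\mathbf 1_{Y(J)}\sigma$. So our operator differs from one of bounded rank by an operator whose squared Hilbert--Schmidt norm is at most
\[
C\sum_{k\ge0}2^{M_0k}2^{-2M_0k}\int_{X(J)\cap\{k_J=k\}}\int_{Y(J)}|K(x-y)|^2\,d\sigma(y)\,d\omega(x)\lesssim1 .
\]
Here we used $\cA^*\le1$: for each $k$ there are boundedly many cubes $x^{(k)}$, and their triples miss $Y(J)$ by (G2). Hence the singular values satisfy $\sum s_l^2/(1+s_l^2)\le C_0$. The same holds if $u_h$ is restricted to a subset of $Y(J)$.

In negative generations put $\cM(J)=\{J\}$; all the forms $\Phi$ vanish there. Now suppose that $\cM(\widehat J)$ has been chosen. Let $\sE'$ be $\Lambda_J$ plus the sum of $\Phi_{J,I}$ over $I\in\cM(\widehat J)\cup\{J\}$. By the above, the traces of these $\Phi_{J,I}$ relative to $\sE'$ add up to at most $C_0$. If $\cM(\widehat J)$ has at least $2C_0$ members, one of them therefore satisfies $\Phi_{J,I}\le\frac12\sE'$, and we remove it. Otherwise we remove nothing. What is left of $\cM(\widehat J)\cup\{J\}$ is $\cM(J)$. By (G1), $\sE_{\widehat J}\le2^M\sE'\le2^{M+1}\sE_J$, and \eqref{grow} follows.
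\end{proof}

\subsubsection{Moving the tail}
Let $J\in\cJ$, let $z\in L^2(\mathbf 1_J\omega)$ have norm at most $1$, and put $\alpha=(a_J^\tau)^*z$. By \eqref{decay} and \eqref{grow}, $|\langle u_h,\alpha\rangle|\lesssim\sE_J(h)^{1/2}$. So there is $h_z$, linear in $z$, with $\sE_J(h_z)\lesssim1$ and $\langle u_h,\alpha\rangle=\sE_J(h,h_z)$ for all $h$. Define
\[
\beta=\sum_{I\in\cM(J)}\Big(\frac{\ell(J)}{\ell(I)}\Big)^M\mathbf 1_{W(I)}u_{h_z},\qquad\zeta=\alpha-\beta .
\]
These functions are supported in $Y(J)$, and have the following properties.
\begin{enumerate}
\item[(Z1)] On $W(J^{(k)})$, the norm of $\alpha$ is $O(2^{-kM})$ and that of $\beta$ is $O(2^{-kM/2})$.
\item[(Z2)] $|\langle u_h,\zeta\rangle|=|\Lambda_J(h,h_z)|\lesssim\Lambda_J(h)^{1/2}$ for all $h\in L^2(\mathbf 1_{X(J)}\omega)$.
\item[(Z3)] On each partner cube in $Y(J)$ we have $\zeta=u_h$ for some $h$ with $\sE_J(h)\lesssim1$.
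\end{enumerate}
For (Z3), note that on such a cube $\alpha$ is $0$ or $u_{\mathsf D_Jz}$, and that $\sE_J(\mathsf D_Jz)\le1+(\cA^*)^2$.

Write $a_J^\tau=b_J^\tau+Z_J^\tau$, where $(b_J^\tau)^*z=\beta$ and $(Z_J^\tau)^*z=\zeta$.

\begin{lemma}\label{molecule}
The family $(Z_J^\tau)_{J\in\cJ}$ is Bessel with constant $O(1)$.
\end{lemma}

\begin{proof}
Let $\zeta$ and $\zeta'=\alpha'-\beta'$ be attached to $J$ and $J'$. Suppose that $\ell(J')=2^{-m}\ell(J)$ with $m\ge0$, and put $\varrho=1+\dist(J,J')/\ell(J)$. We claim that
\begin{equation}\label{two}
|\langle\zeta,\zeta'\rangle|\lesssim\varrho^{-M/2}\qquad\text{and}\qquad|\langle\zeta,\zeta'\rangle|\lesssim\varrho^{M+1}2^{-mM_0/4}.
\end{equation}
Their geometric mean with weights $\frac78$ and $\frac18$ is $O(\varrho^{-2n}2^{-2nm})$. The lemma then follows from Schur's test for the block matrix $(Z_J^\tau(Z_{J'}^\tau)^*)$.

The first bound is immediate from (Z1). For the second let $Q=(J')^{(m)}$, which has the size of $J$. Since $J'$ is good, (Z1) gives $\|\mathbf 1_{Q^c}\zeta'\|\lesssim2^{-mM/4}$. This suffices if $Q$ misses $Y(J)$.

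Otherwise $Q$ lies in a partner cube of some $J^{(k)}$, where $2^k\approx\varrho$, and $\zeta=u_h$ on $Q$ as in (Z3). By (G3), $u_h$ is defined on $Y(J')$, and
\[
\langle\zeta,\zeta'\rangle=\langle u_h,\zeta'\rangle+\langle\zeta,\mathbf 1_{Q^c}\zeta'\rangle-\langle u_h,\mathbf 1_{Q^c}\zeta'\rangle .
\]
The first term is $O(2^{-mM_0/2})$, by (G3) and (Z2) for $J'$. The second is $O(2^{-mM/4})$.

For the third put $b=2k+r_0$. As $J$ is good, $J^{(b)}$ contains $J'$. We split $Y(J')$ into two parts. The sets $W(I)$ with $J'\subset I\subsetneq J^{(b)}$ lie in
\[
Y(J)\cap(2L+1)J^{(b)}=\bigcup_{l<b}W(J^{(l)}).
\]
By \eqref{grow} they contribute $O(2^{b(M+1)/2}2^{-mM/4})$.

The other sets are $W(I)$ with $I=J^{(l)}=(J')^{(l+m)}$ and $l\ge b$. On these, $\alpha'$ contributes at most
\[
C\sum_l2^{l(M+1)/2}2^{-(l+m)M}\lesssim2^{-mM}.
\]
The function $\beta'$ occurs only for the boundedly many $I\in\cM(J')$. By \eqref{mono} these $I$ belong to $\cM(J^{(b)})$, and so
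\[
\|\mathbf 1_{W(I)}u_h\|^2\le2^{(l-b)M}\sE_{J^{(b)}}(h)\lesssim2^{lM+b}.
\]
By (Z1), $\beta'$ therefore contributes $O(2^{b/2}2^{-mM/2})$. Since $2^{b/2}\approx\varrho$, this proves \eqref{two}.
\end{proof}

\subsection{Proof of Proposition \ref{bessel}}
By \eqref{split} and Lemma \ref{molecule}, $(a_J)$ differs by a Bessel family from
\[
a_J'=\sum_{R\text{ near }J}\mathsf D_JTP_R+\sum_\tau b_J^\tau .
\]
So $(a'_J)$ is tested with constant $O(\fS)$. We check the other hypotheses of Theorem \ref{memory}.

The operator $a_J'$ is a sum of boundedly many pieces $b=b\mathbf 1_R$. For each piece there is $I=J^{(k)}\in\bigcup_\tau\cM^\tau(J)$ such that $I$ and $R$ lie in one generation $\mathcal D_i$ and $R\subset(4L+3)I$. We claim that
\begin{equation}\label{piece}
\|b\|\lesssim\fS2^{-kM/2},\qquad\|b(1-P_{i+m})^{1/2}\|\lesssim\fS2^{-kM/2}2^{-m/2}\quad(m\in\mathbb Z).
\end{equation}
For negative $m$ the second bound follows from the first. For $b=\mathsf D_JTP_R$ we have $k=0$, and \eqref{piece} follows from \eqref{rates}.

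For a piece of $b_J^\tau$ we have $b^*z=2^{-kM}\mathbf 1_Ru_{h_z}$, and the first bound is (Z1). By (G2), $X(J)$ misses $(2L+1)R$, and $\dist(x,R)/\ell(R)\ge\max(1,2^{k_J(x)-k})$ on $X(J)$. Cauchy--Schwarz then gives
\[
|\langle v,\mathbf 1_Ru_{h_z}\rangle|^2\le2^{kM_0}\Lambda_J(h_z)\langle G_Rv,v\rangle .
\]
Hence $\mathbf 1_Ru_{h_z}=G_R^{1/2}\varphi$ with $\|\varphi\|\lesssim2^{kM/2}$, and \eqref{rates} proves \eqref{piece}.

Let $I\vee R$ be the smallest dyadic cube containing $I$ and $R$, when it exists, and assign the piece $b$ to this cube. By goodness $I\vee R=J^{(k')}$ with $k\le k'\le2k+r_0$. Since $M\ge64n$, \eqref{piece} implies \eqref{smooth} for $I\vee R$, up to a factor $O(\fS)$. Finally, put
\[
\cM^\sharp(J)=\Big\{I\vee R:I\in\bigcup_\tau\cM^\tau(J),\ \ell(R)=\ell(I),\ R\subset(4L+3)I\Big\}.
\]
This set has bounded cardinality. It satisfies \eqref{mono}, because $J\vee R=\widehat J\vee\widehat R$ for $R\ne J$, and $\widehat J\in\cM^\tau(\widehat J)$. Theorem \ref{memory} shows that $(a_J')$ is Bessel with constant $O(\fS)$. This completes the proofs of Proposition \ref{bessel} and Theorem \ref{main}. \qed

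\subsection{Proof of Corollary \ref{poly}}
Testing was used only on the spaces $V$ of Proposition \ref{cube}. For the kernels in question, every direction has a complex conical neighborhood on which $K$ is a polynomial times a nonvanishing homogeneous holomorphic function. In the plane, for $K\ne0$, the polynomial is a power of a linear form. On the line it is a constant, possibly zero.

Split $Q$ into boundedly many small cubes, and replace the nonvanishing factor of $K(x-\cdot)$ on each by its Taylor polynomial of degree $m$. The pointwise relative error is $O((\ell(Q)/(2\dist(x,Q)))^m)$. So the estimate of Proposition \ref{cube} holds with $V$ a space of piecewise polynomials of degree $O(D+\log1/\varepsilon)$. On this space $T_\delta$ has norm $O(\fT_N^{\rm poly})$ when $N$ is at least this degree. \qed

\section{Proof of Theorem \ref{sharp} on sharpness}

\subsection{Polynomials do not suffice}
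Let $\varphi(u)=u_2-\sin u_1$ on $\R^3$. For $z=(z',z'')\in\R^3\times\R^3$ put
\[
K(z)=|z|^{-d}\varphi(\sqrt2z'/|z|)\,\varphi(-\sqrt2z''/|z|).
\]
If $x=(u,0)$ and $y=(0,v)$ with $u,v\in S^2$, then $|x-y|=\sqrt2$ and $K(x-y)=2^{-d/2}\varphi(u)\varphi(v)$.

Consider the arc $(t,\sin t,(1-t^2-\sin^2t)^{1/2})$, $0\le t\le\frac12$. A polynomial vanishing on it vanishes on $S^2$, because the sine is transcendental and $1-u_1^2-u_2^2$ is not a square. By uniform finiteness there is $m_0=m_0(N)$ such that a polynomial of degree at most $N$ with $m_0$ zeros on the arc vanishes on $S^2$.

Take $m$ points on the arc, and replace each by two nearby points of $S^2$ at which $\varphi=\pm\varepsilon$. Let $\omega$ and $\sigma$ be counting measure on the copies of this set in $S^2\times\{0\}$ and $\{0\}\times S^2$. Up to a scalar, the operator is $\eta\otimes\eta$ with $\eta=\operatorname{sign}\varphi$, which has norm $2m$.

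For small $\varepsilon$, a cube $Q$ separates at most six pairs. If it contains $m_0$ whole pairs, then $\sup_{S^2}|p|\le C_m\|\mathbf 1_Qp\|$ for $\deg p\le N$, and the whole pairs contribute $o(1)\|\mathbf 1_Qp\|$ to $\langle\mathbf 1_Qp,\eta\rangle$ as $\varepsilon\to0$. If it does not, it contains at most $2m_0+6$ points. So $|\langle\mathbf 1_Qp,\eta\rangle|\lesssim_N\|\mathbf 1_Qp\|$ in either case, and both testing constants are $O_N(\sqrt m)$.

\subsection{Smoothness does not suffice}
Let $K(z)=z_2^{-d}\varphi(z_1/z_2)$ for $z_2>0$, and $K(z)=0$ otherwise. We build $\varphi\in C_c^\infty(\R)$ in stages, indexed by a rapidly increasing sequence of primes $q$.

Let $E$ be the incidence matrix of the projective plane of order $q$, and let $m=q^2+q+1$ be its size. Each row and column has $q+1$ ones, and
\begin{equation}\label{plane}
\|Ev\|^2=\|E^*v\|^2=q\|v\|^2+\Big|\sum v_b\Big|^2,\qquad\|E\|=q+1.
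\end{equation}
Choose algebraically independent $t_1<\dots<t_m$ and $s_1<\dots<s_m$ such that the gaps of the $t_a$, followed by those of the $s_b$, increase very rapidly. Arrange that all the differences $t_a-s_b$ lie in an interval of positive numbers whose length is tiny compared with its distance to $0$. Let this distance decrease very rapidly from stage to stage.

Whenever $E_{ab}=1$, give $\varphi$ a narrow bump centered at $t_a-s_b$, of height $(-1)^{a+b}\varepsilon_q$ and shape $\psi(u)=\exp(-u^2/(1-u^2))\mathbf 1_{|u|<1}$. The bumps are disjoint and contain no other differences. Take $\varepsilon_q$ so small that $\varphi$ is smooth. These choices can be made so that an affine image of $\{s_b\}$, or of $\{t_a\}$, meets only $O(q)$ bumps:
\begin{itemize}
\item There are fewer than $q$ bumps from earlier stages.
\item At most two bumps from later stages are met. Indeed, for three points in different later bumps, one gap exceeds the other by a larger factor than occurs for any triple of stage $q$.
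\item At most $q+1$ bumps of stage $q$ are met. By algebraic independence, three centers can be an affine image of three of the $s_b$ only if they share the index $a$. They can be an affine image of three of the $t_a$ only if they share the index $b$. Both statements persist for points in sufficiently narrow bumps.
\end{itemize}

Let $\omega$ and $\sigma$ be counting measure on $\{(t_a,1)\}$ and $\{(s_b,0)\}$. The operator has matrix $\varepsilon_q(-1)^{a+b}E_{ab}$, so $\fN\ge\varepsilon_q(q+1)$.

On the support of $\sigma$, a section is a multiple of $\varphi$ composed with an affine function of $s_b$. So for a test function $v$ in \eqref{test}, the indices split into $O(Nq)$ intervals, on each of which $v$ is a combination of at most $N$ affine copies of $\psi$. By o-minimality of the real exponential field \cite{Wil}, the real and imaginary parts of $v$ have $O_N(q)$ monotone runs. Hence
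\[
\Big|\sum_b(-1)^bv_b\Big|\lesssim_N\sqrt q\,\|v\|,
\]
and the same holds for sums over an interval of indices. A truncation keeps an interval of whole columns and part of one more column. So \eqref{plane} gives $\fT_N\lesssim_N\varepsilon_q\sqrt q$, and likewise $\fT_N^*\lesssim_N\varepsilon_q\sqrt q$. Let $q\to\infty$. \qed

\section{Concluding remarks}

The proof of Theorem \ref{main} uses analyticity only through Propositions \ref{cone} and \ref{cube}. It therefore applies to any kernel $K(x,y)$, locally bounded off the diagonal, for which those two statements and their duals hold at every position and scale and in every orthant.

The number $N$ comes from compactness arguments, and we have no explicit bound for it. We do not know whether $N=1$ suffices, which would be a reproducing kernel thesis for analytic kernels. For the vector of Riesz transforms, \cite{LSVW} goes on to reduce the testing to indicators. Our theorem does not contain that reduction, and the example in the introduction shows that it fails for general kernels. We have not considered exponents $p\ne2$.

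\begin{thebibliography}{LaSaShUr}
\bibitem[AlSaUr]{AlSaUr} M. Alexis, E. T. Sawyer and I. Uriarte-Tuero, \emph{A weak to strong type T1 theorem for general smooth Calder\'on--Zygmund operators with doubling weights, II}, arXiv:2111.06277.
\bibitem[BCTW]{BCTW} K. Bickel, A. Culiuc, S. Treil and B. D. Wick, \emph{Two weight estimates with matrix measures for well localized operators}, arXiv:1611.06667.
\bibitem[BiNo]{BiNo} G. Binyamini and D. Novikov, \emph{The Pila--Wilkie theorem for subanalytic families: a complex analytic approach}, arXiv:1605.04537.
\bibitem[CaLiZh]{CaLiZh} W. Cao, S. Li and M. Zhou, \emph{The two-weight inequality for the Bergman projection}, arXiv:2612.29007.
\bibitem[CPW]{CPW} R. Cluckers, J. Pila and A. Wilkie, \emph{Uniform parameterization of subanalytic sets and diophantine applications}, arXiv:1605.05916.
\bibitem[CuTr]{CuTr} A. Culiuc and S. Treil, \emph{The Carleson embedding theorem with matrix weights}, arXiv:1508.01716.
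\bibitem[DaJo]{DaJo} G. David and J.-L. Journ\'e, \emph{A boundedness criterion for generalized Calder\'on--Zygmund operators}, Ann. of Math. \textbf{120} (1984).
\bibitem[DeDr]{DeDr} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. \textbf{128} (1988).
\bibitem[Dri]{Dri} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem[Hay]{Hay} W. K. Hayman, \emph{Multivalent functions}, 2nd ed., Cambridge University Press, 1994.
\bibitem[Hyt1]{Hyt1} T. Hyt\"onen, \emph{The sharp weighted bound for general Calder\'on--Zygmund operators}, Ann. of Math. \textbf{175} (2012).
\bibitem[Hyt2]{Hyt2} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. London Math. Soc. \textbf{117} (2018).
\bibitem[Lac]{Lac} M. T. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. \textbf{163} (2014).
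\bibitem[LaSaShUr]{LaSaShUr} M. T. Lacey, E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. \textbf{163} (2014).
\bibitem[LSSW]{LSSW} J. Li, E. T. Sawyer, C.-Y. Shen and B. D. Wick, \emph{Quadratic testing for the Hilbert transform and the Riesz transforms}, arXiv:2612.37913.
\bibitem[LSVW]{LSVW} J. Li, C.-Y. Shen, A. Volberg and B. D. Wick, \emph{Two-weight $T1$ theorem for the Riesz transform}, arXiv:2612.32079.
\bibitem[LiRo]{LiRo} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier \textbf{47} (1997).
\bibitem[NTV1]{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003).
\bibitem[NTV2]{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.
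\bibitem[Par]{Par} A. Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994).
\bibitem[RaSaWi]{RaSaWi} R. Rahm, E. T. Sawyer and B. D. Wick, \emph{Weighted Alpert wavelets}, J. Fourier Anal. Appl. \textbf{27} (2021).
\bibitem[Saw]{Saw} E. T. Sawyer, \emph{A $T1$ theorem for general Calder\'on--Zygmund operators with comparable doubling weights, and optimal cancellation conditions}, arXiv:1906.05602.
\bibitem[Wil]{Wil} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996).
\end{thebibliography}
\end{document}
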